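\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathrm D}}
\newcommand{\Lg}{{\mathsf L}}
\newcommand{\LO}{{\mathcal L}_O}
\newcommand{\ig}[1]{\int_\Omega{#1}\;d\gamma}
\newcommand{\Ep}{{\mathcal E}_p}
\newcommand{\Ip}{{\mathcal I}_p}

\begin{document}
\title{On a two-point Bakry-Emery criterion\\ and optimal logarithmic Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a criterion for generalized Poincar\'e inequalities which is expressed by a function of two points. For potentials whose Hessian is bounded from below, it contains the Schr\"odinger criterion of Dolbeault, Nazaret and Savar\'e, and it is necessary as well as sufficient for every exponent $p\in(1,2]$. It also remains non-local at $p=1$. We deduce that the logarithmic Sobolev constant is bounded from below by the first eigenvalue of a one-dimensional operator, built on a modulus of convexity of the potential. This determines the optimal constant in several problems. It is $\pi^2/\mathrm{diam}^2$ for log-concave measures on convex domains of given diameter, and it is the model spectral gap under a curvature-dimension-diameter condition. We also find it for Lipschitz perturbations of uniformly convex potentials, and show that it equals the spectral gap for the quartic double well.
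\end{abstract}

Let $d\gamma=e^{-F}dx$ be a probability measure on a convex domain $\Omega\subset\R^d$. The inequalities of Beckner \cite{Be} connect the logarithmic Sobolev inequality, $p=1$, to the Poincar\'e inequality, $p=2$. We denote their optimal constants by $\Lambda(p)$, normalized so as to equal $1$ in the standard gaussian case. If $V(x)$ is the lowest eigenvalue of $\D^2F(x)$, the Bakry-Emery criterion \cite{BE} reads $\Lambda(p)\ge\inf V$. Dolbeault, Nazaret and Savar\'e \cite[Theorem 1.2]{DNS} replaced $\inf V$ by
\begin{equation}\label{DNS}
\lambda_1(p):=\inf_{w\in H^1(\Omega,d\gamma)\setminus\{0\}}\frac{\ig{\big(2\,\frac{p-1}p\,|\D w|^2+V\,w^2\big)}}{\ig{w^2}}\;.
\end{equation}
As they point out, this condition is not necessary: it gives nothing for the uniform measure on a convex body. Moreover, the kinetic term disappears at $p=1$, where one is back to $\inf V$.

Variable curvature bounds have since been studied in \cite{DEL} on compact manifolds, in \cite{CFG} for $p=2$ and in \cite{St} for $p=1$, among other works. When $F$ is convex, linear functions determine $\Lambda(2)$ up to a universal factor \cite{SZ,BKL}, and the analogous statement for $\Lambda(1)$ has been announced in \cite{OAI}. For $p=2$ there is also a theory of \emph{optimal} bounds, by comparison with one-dimensional models: see \cite{PW,ZY,Kr,CW1,BQ,AC,AN}. For $p=1$, the estimates of \cite{CW2,Wa1} lose constants. Localization reduces the curvature-dimension-diameter problem to a one-dimensional one \cite{Kl,CM}, which Calderon \cite{Ca} solved up to numerical factors when the dimension parameter is infinite. To our knowledge, the exact value was unknown even for non-negative curvature.

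Our first main result, Theorem~\ref{Thm:Main}, is that \emph{$\lambda_1(p)$ can be replaced by a quantity $\mu(p)\ge\lambda_1(p)$, defined on pairs of points, whose positivity characterizes the exponential decay of the entropy if $p>1$}. Our second main result, Theorem~\ref{Thm:Sharp}, is that \emph{the one-dimensional eigenvalue which bounds the spectral gap in \cite{CW1,AC,AN} also bounds the logarithmic Sobolev constant, with no loss}. Since $\Lambda(p)\le\Lambda(2)$, this estimate is optimal on the whole range $p\in[1,2]$ whenever it is optimal for $p=2$.

Several ingredients come from earlier work. The two-point maximum principle is that of \cite{AC}, the analytic form of coupling by reflection \cite{CW1}. It is known that such couplings also apply to Hamilton-Jacobi equations \cite{Co}. For finite Markov chains, Caputo, M\"unch and Salez \cite{CMS}, following M\"unch, deduce entropy inequalities from Lipschitz estimates applied to the logarithm of an optimizer. Lemma~\ref{Lem:Iteration} is in the same spirit, with powers in place of logarithms, and with an iteration related to the power method of \cite{Bo} in place of optimizers.

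\section{A two-point criterion for the Ornstein-Uhlenbeck flow}

\subsection{Notations and a contraction estimate}

In this section, $\Omega$ is either $\R^d$ or a convex domain with smooth boundary and outgoing unit normal $n$. We assume that $F\in C^2(\bar\Omega)$ and that
\begin{equation}\label{Semiconvex}
\D^2F\ge-K\quad\mbox{for some }K\ge0\;.
\end{equation}
This is automatic if $\Omega$ is bounded, and $K$ does not enter the rates. Let $\Lg:=\Delta-\D F\cdot\D$, and let $P_t$ be the symmetric Markov semigroup generated by $\Lg$ with Neumann conditions. If $s_0$ is bounded and continuous on $\bar\Omega$, then $P_ts_0$ is a classical solution for $t>0$ and is continuous up to $t=0$, by local parabolic regularity. Norms and scalar products refer to $d\gamma$.

For $v=P_tv_0$, with $v_0\ge0$ and $\ig{v_0}=1$, the entropy and the Fisher information are
\[
\Ep(t):=\frac1{p-1}\ig{(v^p-1)}\;,\qquad\Ip(t):=\frac4p\ig{|\D v^{p/2}|^2}=-\frac d{dt}\Ep(t)\;,
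\]
with $\mathcal E_1:=\ig{v\log v}$. Set
\[
a:=2\,\frac{p-1}p\in[0,1]\;,\qquad q:=\frac2p=2-a\;.
\]
We define $\Lambda(p)$ as the largest constant such that $\Ip\ge2\,\Lambda(p)\,\Ep$, that is,
\begin{equation}\label{Beckner}
\frac{\Lambda(p)}a\,\big(\|u\|_2^2-\|u\|_q^2\big)\le\|\D u\|_2^2\quad\forall\;u\in H^1(\Omega,d\gamma)\;.
\end{equation}
For $p=1$, the left hand side is replaced by $\frac12\,\Lambda(1)\ig{u^2\log(u^2/\|u\|_2^2)}$, in accordance with the limit $a\to0$. The number $\Lambda(2)$ is the spectral gap, and an expansion around $u=1$ gives $\Lambda(p)\le\Lambda(2)$.

To an orthogonal matrix $O$ we associate the operator, acting on functions of two points,
\[
\LO\varphi(x,y):=\Delta_z\big[\varphi(x+z,y+Oz)\big]_{z=0}-\D F(x)\cdot\D_x\varphi-\D F(y)\cdot\D_y\varphi\;.
\]
It maps $f_1(x)+f_2(y)$ to $\Lg f_1(x)+\Lg f_2(y)$.

Let $\omega$ be a continuous function on $\bar\Omega\times\bar\Omega$ with $\omega(x,y)\ge c\,\min\{|x-y|,1\}$ for some $c>0$. We say that $\omega$ is a \emph{$p$-barrier of rate $\lambda$} if the following holds. For each pair $x\ne y$, there are an orthogonal matrix $O$ and a $C^2$ function $\varphi$ such that $\varphi\ge\omega$ near $(x,y)$, $\varphi(x,y)=\omega(x,y)$ and, at the point $(x,y)$,
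\begin{gather}
\D_x\varphi\cdot n(x)\ge0\ \mbox{ if }x\in\partial\Omega\;,\qquad\D_y\varphi\cdot n(y)\ge0\ \mbox{ if }y\in\partial\Omega\;,\label{BC}\\
\LO\varphi+\frac{1-a}a\,\frac{\big(|\D_x\varphi|-|\D_y\varphi|\big)_+^2}\varphi\le-\lambda\,\varphi\;.\label{Barrier}
\end{gather}
For $p=1$, \eqref{Barrier} means that $|\D_x\varphi|\le|\D_y\varphi|$ and $\LO\varphi\le-\lambda\,\varphi$. Thus a $1$-barrier is a $p$-barrier of the same rate for all $p$. If $\omega$ is $C^2$ off the diagonal, one can take $\varphi=\omega$. Our criterion is based on
\[
\mu(p):=\sup\big\{\lambda\ge0\,:\,\mbox{there is a $p$-barrier of rate }\lambda\big\}\;.
\]
The set is not empty, because $\omega=1$ has rate $0$.

The basic example is radial. Write $x-y=2\,r\,\xi$ with $r>0$, $|\xi|=1$, and let $\omega=2\,\phi(r)$ with $\phi'\ge0$. For the reflection $O=\mathrm{Id}-2\,\xi\otimes\xi$ and $z$ small, we have $\omega(x+z,y+Oz)=2\,\phi(r+z\cdot\xi)$. Hence
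\begin{equation}\label{Radial}
\D_x\omega=-\D_y\omega=\phi'(r)\,\xi\;,\qquad\LO\omega=2\,\phi''(r)-\phi'(r)\,\big(\D F(x)-\D F(y)\big)\cdot\xi\;.
\end{equation}
Condition \eqref{BC} follows from the convexity of $\Omega$, and the singular term of \eqref{Barrier} vanishes.

Given a barrier, let $[f]$ be the smallest $Q\in[0,\infty]$ such that $f(x)-f(y)\le Q\,\omega(x,y)$ for all $x\neq y$.

\begin{lem}\label{Lem:Contraction}
Let $p\in(1,2]$ and let $\omega$ be a $p$-barrier of rate $\lambda$. For any bounded continuous $s_0\ge0$,
\begin{equation}\label{Contraction}
\big[(P_ts_0)^a\big]\le e^{-\lambda t}\,\big[s_0^a\big]\quad\forall\;t\ge0\;.
\end{equation}
\end{lem}

\begin{proof}
Fix $x_0\in\Omega$ and let $U:=1+|x-x_0|^2$. Then $\D U\cdot n>0$ on $\partial\Omega$, and \eqref{Semiconvex} gives $\Lg U<C\,U$ for some $C>0$. For $\varepsilon>0$, set
\[
s^\pm:=P_ts_0\pm\varepsilon\,e^{Ct}\,U\;,\qquad f^\pm:=\big(\max\{s^\pm,0\}\big)^a\;.
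\]
Wherever $s^\pm>0$, the chain rule shows that
\begin{equation}\label{SubSuper}
\pm\Big(\partial_tf^\pm-\Lg f^\pm-\frac{1-a}a\,\frac{|\D f^\pm|^2}{f^\pm}\Big)>0\;,\qquad\pm\,\D f^\pm\cdot n>0\ \mbox{ on }\partial\Omega\;.
\end{equation}
Let $[s_0^a]<Q<\infty$. It is enough to prove, for all such $Q$ and $\varepsilon$, that
\[
Z(t,x,y):=f^-(t,x)-f^+(t,y)-Q\,e^{-\lambda t}\,\omega(x,y)<0\;.
\]
This holds if $t=0$ or if $x=y$. It also holds for all $t$ if $|x|$ or $|y|$ is large, because $P_ts_0$ is bounded. If it fails somewhere, there are therefore a first time $t>0$ and a pair $x\ne y$ at which $Z=0$. With $\rho:=Q\,e^{-\lambda t}$, we have $f^-(x)=f^+(y)+\rho\,\omega(x,y)$ and $f^+(y)>0$.

Replace $\omega$ by the function $\varphi$ attached to $(x,y)$. Then $Z(t,\cdot,\cdot)$ still has a local maximum at $(x,y)$, and $\partial_tZ\ge0$ there. Neither point is on $\partial\Omega$, since by \eqref{BC} and \eqref{SubSuper} the corresponding outgoing derivative of $Z$ would be negative. With $A:=|\D_x\varphi|$ and $B:=|\D_y\varphi|$, the conditions for an interior maximum give
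\[
|\D f^-(x)|=\rho\,A\;,\qquad|\D f^+(y)|=\rho\,B\;,\qquad\Lg f^-(x)-\Lg f^+(y)\le\rho\,\LO\varphi\;.
\]
Since $A\le B+(A-B)_+$, the Cauchy-Schwarz inequality yields
\[
\frac{A^2}{f^+(y)+\rho\,\varphi}\le\frac{B^2}{f^+(y)}+\frac{(A-B)_+^2}{\rho\,\varphi}\;.
\]
Using \eqref{SubSuper} and then \eqref{Barrier}, we reach the contradiction
\[
0\le\partial_tZ<\rho\,\Big(\LO\varphi+\frac{1-a}a\,\frac{(A-B)_+^2}\varphi+\lambda\,\varphi\Big)\le0\;.\qedhere
\]
\end{proof}

\subsection{From contraction to a functional inequality}

We now convert \eqref{Contraction} into \eqref{Beckner}, with the same constant.

\begin{lem}\label{Lem:Iteration}
For any $p\in[1,2]$, we have $\Lambda(p)\ge\mu(p)$.
\end{lem}

\begin{proof}
Assume first that $p>1$, and let $\omega$ be a $p$-barrier of rate $\lambda>0$. Fix $\tau>0$ and $\lambda'\in(0,\lambda)$, and define
\[
\theta:=1-e^{-\lambda'\tau/a}\;,\qquad\Psi(s):=(1-\theta)\,\|s\|_2^2+\theta\,\|s\|_q^2\;,\qquad J(s):=\langle s,P_\tau s\rangle-\Psi(s)\;.
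\]
We claim that $J\le0$ on non-negative functions of $L^2(\Omega,d\gamma)$. By density, it suffices to consider $s_0$ such that $0\le s_0\le M$ for some $M>0$ and $s_0^a$ is Lipschitz. Then $[s_0^a]<\infty$.

Given $s_k$, let $s_{k+1}$ be the maximizer of the continuous, strictly concave functional $2\,\langle s,P_\tau s_k\rangle-\Psi(s)$ on the weakly compact convex set $\{0\le s\le M\}$ of $L^2(\Omega,d\gamma)$. As $P_\tau$ is symmetric and positive semi-definite,
\begin{equation}\label{Ascent}
J(s_{k+1})\ge2\,\langle s_{k+1},P_\tau s_k\rangle-\Psi(s_{k+1})-\langle s_k,P_\tau s_k\rangle\ge J(s_k)\;.
\end{equation}
Let $m:=\|s_{k+1}\|_q^a$ and $G(\sigma):=(1-\theta)\,\sigma+\theta\,m\,\sigma^{1-a}$, where $\sigma^0=1$. The optimality condition is
\[
\big\langle P_\tau s_k-G(s_{k+1}),\,s-s_{k+1}\big\rangle\le0\quad\mbox{whenever }0\le s\le M\;.
\]
It means that $G(s_{k+1})$ is the pointwise projection of $P_\tau s_k$ on $[G(0),G(M)]$. In particular $s_{k+1}$ is continuous.

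As a function of $f=\sigma^a\in[0,\infty)$,
\[
G(\sigma)^a=f^{1-a}\,\big((1-\theta)\,f+\theta\,m\big)^a
\]
is a weighted geometric mean of affine functions, and so it is concave. Its slope at infinity is $(1-\theta)^a=e^{-\lambda'\tau}$, hence its slope is everywhere at least $e^{-\lambda'\tau}$. Therefore $s_{k+1}^a$ is a non-decreasing, $e^{\lambda'\tau}$-Lipschitz function of $(P_\tau s_k)^a$. By Lemma~\ref{Lem:Contraction},
\[
[s_{k+1}^a]\le e^{\lambda'\tau}\,\big[(P_\tau s_k)^a\big]\le e^{-(\lambda-\lambda')\tau}\,[s_k^a]\;.
\]
Thus $s_k^a(x)-s_k^a(y)\to0$ for all $x$ and $y$. Since $0\le s_k\le M$, a subsequence converges to a constant, pointwise and in $L^2(\Omega,d\gamma)$. The functional $J$ vanishes on constants, so \eqref{Ascent} gives $J(s_0)\le0$, as claimed.

For $u\in H^1(\Omega,d\gamma)$ and $s=|u|$, the claim and the spectral theorem give
\[
\theta\,\big(\|u\|_2^2-\|u\|_q^2\big)\le\langle s,s-P_\tau s\rangle\le\tau\,\|\D u\|_2^2\;.
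\]
Divide by $\tau$, let $\tau\to0$ and then $\lambda'\to\lambda$. This proves that $\Lambda(p)\ge\lambda$.

Finally, if there is a $1$-barrier of rate $\lambda$, then \eqref{Beckner} holds with the constant $\lambda$ for all $p>1$, and we let $p\to1$.
\end{proof}

\subsection{A necessary and sufficient condition}

We shall use the following standard fact twice. Let $a>0$. Let $\mathsf V$ be smooth and bounded from below, and assume that the quadratic form of $-a\,\Lg+\mathsf V$ on $H^1(\Omega,d\gamma)$ has a positive lower bound. Then for any smooth $k\ge0$ in $L^2(\Omega,d\gamma)$, there exists $W\in C^2(\bar\Omega)$ such that
\begin{equation}\label{Elliptic}
-a\,\Lg W+\mathsf V\,W=k\;,\qquad W\ge0\;,\qquad\D W\cdot n>0\ \mbox{ on }\partial\Omega\;.
\end{equation}
Indeed, choose a smooth positive Neumann datum which decays fast enough to define a bounded linear form on $H^1(\Omega,d\gamma)$, and apply the Lax-Milgram lemma on the form domain. Testing with the negative part gives $W\ge0$, and local Schauder estimates give the regularity.

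\begin{thm}\label{Thm:Main}
Under the assumptions of this section, the following properties hold.
\begin{enumerate}
\item[(i)] For any $p\in[1,2]$, we have $\lambda_1(p)\le\mu(p)\le\Lambda(p)$.
\item[(ii)] If $p\in[1,2]$ and $\mu(p)>0$, then for any $t\ge0$,
\[
\Ep(t)\le\Ep(0)\,e^{-2\,\mu(p)\,t}\;,\qquad\Ip(t)\le e\,\Big(1+\frac K{\mu(p)}\Big)\,\Ip(0)\,e^{-2\,\mu(p)\,t}\;.
\]
\item[(iii)] If $p\in(1,2]$, then $\mu(p)>0$ if and only if $\Lambda(p)>0$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) In view of Lemma~\ref{Lem:Iteration}, we only need a barrier of rate $\lambda$ for each $\lambda$ with $0<\lambda<\lambda_1(p)$. If $p=1$, then $\lambda_1(1)=\inf V$, and $\omega=|x-y|$ works by \eqref{Radial}.

Let $p>1$. Choose a smooth $\tilde V$ with $V-\eta\le\tilde V\le V$, where $0<\eta<\lambda_1(p)-\lambda$. Solve \eqref{Elliptic} with $\mathsf V=\tilde V-\lambda$ and the constant $k=K+\eta+\lambda$. Then $w:=1+W$ satisfies $a\,\Lg w\le(V-\lambda)\,w$, so that $h:=w^a\ge1$ satisfies
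\begin{equation}\label{Ground}
\Lg h-V\,h\le-\lambda\,h-\frac{1-a}a\,\frac{|\D h|^2}h\;,\qquad\D h\cdot n>0\ \mbox{ on }\partial\Omega\;.
\end{equation}
Let $\ell(\sigma):=\int h(\sigma)\,|\dot\sigma|\,dt$, and let $\omega(x,y)\ge|x-y|$ be the infimum of $\ell$ over the Lipschitz curves from $y$ to $x$ in $\bar\Omega$. Fix $x\ne y$. Since $h\ge1$, the infimum is achieved by a curve $\sigma:[0,T]\to\bar\Omega$, which we parametrize so that $|\dot\sigma|=1$.

Let $\Pi$ be the projection on $\bar\Omega$. As $\D h\cdot n>0$, we can extend $h$ as a $C^2$ function to an open neighbourhood of $\bar\Omega$ on which $h\ge h\circ\Pi$. The map $\Pi$ is $1$-Lipschitz, so it does not increase $\ell$ for curves in this neighbourhood. Hence $\sigma$ is also minimizing among these curves, and it solves $\frac d{dt}\big(h(\sigma)\,\dot\sigma\big)=\D h(\sigma)$. For the same reason, the function
\[
\varphi(x',y'):=\ell\Big(t\mapsto\sigma(t)+\tfrac tT\,(x'-x)+\big(1-\tfrac tT\big)\,(y'-y)\Big)\;,
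\]
which is $C^2$ near $(x,y)$, touches $\omega$ from above at $(x,y)$. By the first variation formula,
\[
\D_x\varphi=h(x)\,\dot\sigma(T)\;,\qquad\D_y\varphi=-h(y)\,\dot\sigma(0)\;.
\]
This implies \eqref{BC}, because $\sigma$ lies in $\bar\Omega$. With $O=\mathrm{Id}$, the equation of $\sigma$ and \eqref{Ground} give
\begin{align*}
\LO\varphi&=\int_0^T\Delta h\,dt-\Big[h\,\D F\cdot\dot\sigma\Big]_0^T=\int_0^T\big(\Lg h-h\,\D^2F\,\dot\sigma\cdot\dot\sigma\big)\,dt\\
&\le-\lambda\,\varphi-\frac{1-a}a\int_0^T\frac{|\D h|^2}h\,dt\le-\lambda\,\varphi-\frac{1-a}a\,\frac{\big(h(x)-h(y)\big)^2}\varphi\;.
\end{align*}
The last step is the Cauchy-Schwarz inequality, with $\varphi(x,y)=\int_0^Th\,dt$. This proves \eqref{Barrier}.

\smallskip
(ii) Write $\mu=\mu(p)$. The first estimate follows from $\Ip\ge2\,\mu\,\Ep$. Under \eqref{Semiconvex}, the Bakry-Emery estimate gives $\Ip(t)\le e^{2K(t-t')}\,\Ip(t')$ for $t'\le t$; see \cite{BE}, and \cite{Wa2} for convex boundaries. Let $\tau:=1/(2K+2\mu)$. For $t\le\tau$, the choice $t'=0$ already proves the second estimate. For $t\ge\tau$, it follows from
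\[
\tau\,e^{-2K\tau}\,\Ip(t)\le\int_{t-\tau}^t\Ip(t')\,dt'\le\Ep(t-\tau)\le\frac{\Ip(0)}{2\,\mu}\,e^{-2\mu(t-\tau)}\;.
\]

(iii) Assume that $\Lambda(p)>0$, so that $\Lambda(2)>0$. We build a Lyapunov function as in \cite{CGZ} and add it to a radial function as in \cite{EGZ}. Take $\chi\in C_c^\infty(\Omega)$ with $\chi\ge0$ and $\chi\not\equiv0$. By the Poincar\'e inequality, $-\Lg+\chi\ge2\,\delta$ in the sense of forms for some $\delta>0$. Choose a smooth $k\ge0$ in $L^2(\Omega,d\gamma)$ which tends to $+\infty$ as $|x|\to\infty$. Let $W$ be given by \eqref{Elliptic} for the operator $-\Lg+\chi-\delta$. The function
\[
S:=\Lg W+\delta\,W=\chi\,W-k
\]
is bounded from above and tends to $-\infty$ at infinity. Hence there is an $r_0$ such that $S(x)+S(y)\le-1$ whenever $|x-y|\ge2\,r_0$.

Let $\phi(r):=C\int_0^re^{-t-Kt^2/2}\,dt$, with $C>0$ so large that $2\,\phi'\ge1+2\sup S$ on $[0,r_0]$. Then $\phi$ is bounded and $\phi''+K\,r\,\phi'=-\phi'$. By \eqref{Semiconvex} and \eqref{Radial}, the function $\omega:=2\,\phi(|x-y|/2)+W(x)+W(y)$ satisfies \eqref{BC} and
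\[
\LO\omega\le-2\,\phi'+S(x)+S(y)-\delta\,\big(W(x)+W(y)\big)\le-1-\delta\,\big(W(x)+W(y)\big)\le-\lambda\,\omega\;,
\]
where $\lambda:=\min\{\delta,1/(2\sup\phi)\}$. Finally,
\[
\LO(\omega^a)=a\,\omega^{a-1}\,\LO\omega-a\,(1-a)\,\omega^{a-2}\,\big|\D_x\omega+O^T\D_y\omega\big|^2\;,
\]
and $|\D_x\omega+O^T\D_y\omega|\ge|\D_x\omega|-|\D_y\omega|$. So $\omega^a$ is a $p$-barrier of rate $a\,\lambda>0$. The converse implication is contained in (i).
\end{proof}

In \cite{DNS}, the Fisher information decays at the rate $2\,\lambda_1(p)$ with no prefactor. For the improved rate, a prefactor cannot be avoided in general, as the third example below will show.

\section{The limit case and optimal constants}

\subsection{A linear eigenvalue problem}

From now on, $\Omega$ is any open convex set of diameter at most $2R$, with $R\in(0,\infty]$, and $F$ is locally Lipschitz in $\Omega$. We assume neither \eqref{Semiconvex} nor any smoothness of $\partial\Omega$. A continuous function $b:[0,R)\to\R$, of arbitrary sign, is a \emph{modulus of convexity} of $F$ if
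\begin{equation}\label{Modulus}
\big(\D F(x)-\D F(y)\big)\cdot\frac{x-y}{|x-y|}\ge2\,b\Big(\frac{|x-y|}2\Big)
\end{equation}
for all points $x\ne y$ at which $F$ is differentiable. This condition only involves integrals of the Hessian along segments. Let $B(r):=\int_0^rb$, and let $\bar\lambda=\bar\lambda(b,R)\ge0$ be the largest constant such that
\begin{equation}\label{Model}
\bar\lambda\int_0^R\psi^2\,e^{-B}\,dr\le\int_0^R|\psi'|^2\,e^{-B}\,dr
\end{equation}
for all locally Lipschitz functions $\psi$ on $[0,R)$ with $\psi(0)=0$.

\begin{thm}\label{Thm:Sharp}
If $b$ is a modulus of convexity of $F$, then $\Lambda(p)\ge\bar\lambda$ for all $p\in[1,2]$. In particular, $\Ep(t)\le\Ep(0)\,e^{-2\bar\lambda t}$ for any $t\ge0$, and
\[
\bar\lambda\ig{u^2\,\log\Big(\frac{u^2}{\|u\|_2^2}\Big)}\le2\ig{|\D u|^2}\quad\forall\;u\in H^1(\Omega,d\gamma)\;.
\]
\end{thm}

\begin{proof}
We may assume that $\bar\lambda>0$. Let $\phi\in C^2([0,R))$ solve
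\[
\phi''-b\,\phi'=-\bar\lambda\,\phi\;,\qquad\phi(0)=0\;,\qquad\phi'(0)=1\;.
\]
If $\phi'$ had a first zero $r_0<R$, the function $\psi(r):=\phi(\min\{r,r_0\})$ would have finite energy and would satisfy
\[
\int_0^R|\psi'|^2\,e^{-B}\,dr=\bar\lambda\int_0^{r_0}\phi^2\,e^{-B}\,dr<\bar\lambda\int_0^R\psi^2\,e^{-B}\,dr\;,
\]
contrary to \eqref{Model}. Hence $\phi'>0$ on $[0,R)$.

Let $\Omega'$ be a smooth bounded convex domain whose closure lies in $\Omega$, and let $F_\varepsilon$ be a mollification of $F$. Condition \eqref{Modulus} is preserved by translations and averages, so $F_\varepsilon$ satisfies it on $\overline{\Omega'}$ for small $\varepsilon$. Consider $\omega:=2\,\phi(|x-y|/2)$. For the potential $F_\varepsilon$, \eqref{Radial} gives
\[
|\D_x\omega|=|\D_y\omega|\;,\qquad\LO\omega\le2\,(\phi''-b\,\phi')=-\bar\lambda\,\omega\;.
\]
Thus $\omega$ is a $1$-barrier of rate $\bar\lambda$ on $\Omega'$. By Lemma~\ref{Lem:Iteration}, Inequality \eqref{Beckner} holds with the constant $\bar\lambda$, for all $p\in[1,2]$, for the normalized measure $e^{-F_\varepsilon}dx$ on $\Omega'$. For bounded $u$, we let $\varepsilon\to0$ and then let $\Omega'$ increase to $\Omega$. The general case follows by truncation.
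\end{proof}

The bound is achieved whenever the modulus is itself convex.

\begin{cor}\label{Cor:Equality}
Let $b$ be continuous and convex on $[0,R)$, with $b(0)\le0$ and $e^{-B}$ integrable. If $\Omega=(-R,R)$ and $F(x)=B(|x|)$ up to an additive constant, then $b$ is a modulus of convexity of $F$, and
\[
\Lambda(p)=\bar\lambda\quad\forall\;p\in[1,2]\;.
\]
In particular, if $F\in C^1(-R,R)$ is even and $F'$ is convex on $[0,R)$, then the logarithmic Sobolev constant is equal to the spectral gap.
\end{cor}

\begin{proof}
Let $x-y=2\,r>0$. If $y<0<x$, then $F'(x)-F'(y)=b(x)+b(-y)\ge2\,b(r)$. If $0<y<x$, then
\[
F'(x)-F'(y)=b(x)-b(y)\ge b(2r)-b(0)\ge2\,b(r)-2\,b(0)\ge2\,b(r)\;.
\]
The case $y<x<0$ is symmetric. Theorem~\ref{Thm:Sharp} now gives $\bar\lambda\le\Lambda(p)\le\Lambda(2)$. Applying the Poincar\'e inequality to the odd extensions of truncations of $\psi$, we get $\Lambda(2)\le\bar\lambda$.
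\end{proof}

\subsection{Three examples}

\subsubsection*{1) Bounded convex domains}

If $F$ is convex and $R<\infty$, we take $b=0$, for which $\bar\lambda=\pi^2/(2R)^2$. Hence
\[
\Lambda(p)\ge\frac{\pi^2}{(\mathrm{diam}\,\Omega)^2}\quad\forall\;p\in[1,2]\;.
\]
The Payne-Weinberger bound \cite{PW} therefore holds for the logarithmic Sobolev constant. Thin boxes with constant $F$ show that it is optimal for every $d$ and every $p$. For constant $F$, the quantity \eqref{DNS} is zero.

\subsubsection*{2) Lipschitz perturbations}

Let $\Omega=\R^d$ and $F=F_0+H$, where $\D^2F_0\ge1$ and $|\D H|\le L$. The perturbation may be unbounded. Here $b(r)=r-L$, so that $\Lambda(p)\ge\bar\lambda$, where $\bar\lambda$ is the first Dirichlet eigenvalue of $-\psi''+x\,\psi'$ on $(-L,\infty)$. By Corollary~\ref{Cor:Equality} and the use of test functions of $x_1$ only, equality holds for $F=\frac12\,|x|^2-L\,|x_1|$, for all $L$, $d$ and $p$. Muckenhoupt's criterion \cite{Mu} states that
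\[
\frac1{4\,\mathsf M}\le\bar\lambda\le\frac1{\mathsf M}\;,\qquad\mathsf M:=\sup_{x>-L}\int_{-L}^xe^{t^2/2}\,dt\int_x^\infty e^{-t^2/2}\,dt\;.
\]
Thus $\bar\lambda$ is of the order of $(1+L)\,e^{-L^2/2}$. For comparison, the Lipschitz transport maps of \cite{BP} give $\Lambda(1)\ge e^{-L^2-4L}$.

\subsubsection*{3) Powers and double wells}

On $\Omega=\R$, Corollary~\ref{Cor:Equality} applies to $F=|x|^\beta/\beta$ for $\beta\ge2$, and to $F=\frac14\,x^4-\frac\beta2\,x^2$ for any $\beta\in\R$. In both cases $\Lambda(1)=\Lambda(2)>0$, while $\lambda_1(1)$ equals $0$ in the first case if $\beta>2$, and $-\beta$ in the second one.

The double well is Helffer's example for the failure of the super-integral criterion, see \cite{Le}. With $f=\log v$, that criterion asks for a positive lower bound on the ratio to $\mathcal I_1$ of
\[
-\frac12\,\frac d{dt}\mathcal I_1=\int_\R\big(|f''|^2+F''\,|f'|^2\big)\,v\,d\gamma\;.
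\]
If $v\,d\gamma$ is the centered gaussian of variance $2/\beta$, then $f'=x^3-\frac32\,\beta\,x$, and the integral equals $-\frac94\,\beta^2+O(1)$ as $\beta\to\infty$. So $\mathcal I_1$ may increase, and the prefactor in Theorem~\ref{Thm:Main} cannot be replaced by $1$. The two-point criterion gives the exact constant in a case where the super-integral criterion gives none.

\subsection{Curvature, dimension and diameter}

Let $M$ be a geodesically convex Riemannian manifold of dimension $d\ge2$ and diameter at most $2R<\infty$, with a probability measure $\gamma$ of smooth positive density. Assume the condition $CD(\kappa,N)$ for some $\kappa\in\R$ and $N\in[d,\infty]$. If $\kappa>0$ and $N<\infty$, we may suppose that $2R\le\pi\sqrt{(N-1)/\kappa}$, by the Bonnet-Myers theorem. Let $b$ solve
\begin{equation}\label{Riccati}
b'=\kappa+\frac{b^2}{N-1}\ \mbox{ on }[0,R)\;,\qquad b(0)=0\;.
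\end{equation}
Then $\bar\lambda(b,R)$ is the optimal lower bound on the spectral gap under these assumptions \cite{Kr,BQ,AN}. We define $\Lambda(p)$ by \eqref{Beckner}, for bounded Lipschitz functions on $M$.

\begin{cor}\label{Cor:CDD}
Under the above assumptions, $\Lambda(p)\ge\bar\lambda(b,R)$ for all $p\in[1,2]$, and this bound is optimal. In particular, the Zhong-Yang bound $\pi^2/(\mathrm{diam}\,M)^2$ holds for the logarithmic Sobolev constant if $\kappa=0$.
\end{cor}

\begin{proof}
Let $u$ be bounded and Lipschitz, with $\int_M|u|^q\,d\gamma=1$. We apply Klartag's needle decomposition \cite[Theorem 1.2]{Kl} to $|u|^q-1$. It represents $\gamma$ as a mixture of probability measures $\gamma_I$ such that $\int|u|^q\,d\gamma_I=1$. Each $\gamma_I$ is either a Dirac mass, or a measure $e^{-\Phi(t)}\,dt$ on a minimizing geodesic, parametrized by arclength on an open interval, where $\Phi$ is smooth and
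\[
\Phi''\ge\kappa+\frac{|\Phi'|^2}{N-1}\;.
\]
In the second case, fix a point $t$ of the interval and let $m(r):=\frac12\big(\Phi'(t+r)-\Phi'(t-r)\big)$. Then $m(0)=0$ and
\[
m'(r)\ge\kappa+\frac{\Phi'(t+r)^2+\Phi'(t-r)^2}{2\,(N-1)}\ge\kappa+\frac{m(r)^2}{N-1}\;.
\]
By comparison with \eqref{Riccati}, $m\ge b$. So $b$ is a modulus of convexity of $\Phi$, on an interval of length at most $2R$. Theorem~\ref{Thm:Sharp} gives
\[
\frac{\bar\lambda}a\int(u^2-1)\,d\gamma_I\le\int|\D u|^2\,d\gamma_I\quad\mbox{if }p>1\;,\qquad\frac{\bar\lambda}2\int u^2\log u^2\,d\gamma_I\le\int|\D u|^2\,d\gamma_I\quad\mbox{if }p=1\;.
\]
These inequalities are trivial for the Dirac masses. Averaging over $I$ proves the bound. Optimality follows from $\Lambda(p)\le\Lambda(2)$.
\end{proof}

\section{Conclusion}

Condition \eqref{Barrier} contains two mechanisms. With $O=\mathrm{Id}$ and a conformal distance, it gives back the Schr\"odinger eigenvalue of \cite{DNS}, and the term in $1/a$ explains why that eigenvalue degenerates as $p\to1$. With a reflection and a function of $|x-y|$, this term vanishes. The rate is then independent of $p$, so that the optimal spectral gap bounds become optimal logarithmic Sobolev bounds.

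Some questions are not settled here. Theorem~\ref{Thm:Main} uses a smooth boundary and the qualitative assumption \eqref{Semiconvex}, which is not made in \cite{DNS}; Theorem~\ref{Thm:Sharp} needs neither. Necessity is proved only for $p>1$, and we do not claim that $\mu(p)=\Lambda(p)$ for every potential. Finally, we have not considered the weighted porous media equations studied in the second part of \cite{DNS}.

\end{document}
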